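\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\logit}{logit}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Block structure of upper tails]{Block structure and error terms for upper tails of subgraph counts in dense random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For fixed $0<p<r<1$, the probability that $G(n,p)$ has as many copies of a graph $F$ as $G(n,r)$ has on average is governed by a variational problem over graphons. We prove that for all $F$, $p$ and $r$, every minimizer is a step function with finitely many blocks. We also prove that the minimum gives the logarithm of the probability up to an error $O(n\log n)$, which is best possible in general. Three examples are treated: (1) For regular graphs, there are at most two blocks in a neighborhood of the whole replica symmetric region. (2) For triangles, the number of blocks is bounded by an absolute constant, and it is at most two outside a compact subset of the symmetry breaking region. (3) For trees, the number of blocks can be arbitrarily large.
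\end{abstract}

\subjclass[2020]{60F10, 05C80}
\keywords{Large deviation, Erd\H{o}s--R\'enyi random graph, graphon, symmetry breaking, mean field approximation}

\maketitle

\section{Introduction}\label{sec:intro}

In 2010, Chatterjee and Dey \cite{CD} found the exponential rate of the upper tail of the number of triangles in $G(n,p)$, with a relative error $O(n^{-1/2})$. Their theorem, and its version for other subgraphs, covers only a part of the parameter space. Chatterjee and Varadhan \cite{CV} then expressed the rate for all parameters as the value of an infinite-dimensional variational problem. For regular subgraphs, Lubetzky and Zhao \cite{LZ} determined when the minimizer is constant, and asked whether it has two blocks in all other cases. This was recently confirmed close to the phase boundary, apart from one exceptional point, by Lim, Im, Kim, Nam and Yang \cite{LIKNY}. Here we show that the problem is finite-dimensional for every subgraph and all parameters, obtain the optimal general error term, and study the number of blocks in three examples.

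Section \ref{sec:results} contains the statements, a comparison with earlier work, and outlines of the main arguments. Section \ref{sec:proof} contains the proofs.

\section{Results and examples}\label{sec:results}

Let $F$ be a simple graph with $v$ vertices and $m$ edges. We assume throughout that some vertex has degree at least two; for a matching, the problem below is solved by a constant. Let $N_n$ be the number of copies of $F$ in $G(n,p)$. For $0<p<r<1$, consider the event
\[
\cE_n=\biggl\{N_n\ge \frac{v!}{|\mathrm{Aut}(F)|}\binom{n}{v}r^m\biggr\}.
\]
A graphon is a symmetric measurable function $W:[0,1]^2\to[0,1]$. Put
\[
I_p(w)=w\log\frac wp+(1-w)\log\frac{1-w}{1-p},\qquad
t(F,W)=\int\prod_{ab\in E(F)}W(x_a,x_b)\,dx .
\]
For a function $f$ on $[0,1]$ or $[0,1]^2$, we write $I_p(f)$ for the integral of $I_p\circ f$. For $\tau\le1$, define
\begin{equation}\label{eq:var}
\phi(\tau)=\phi_{F,p}(\tau)=\inf\{I_p(W): t(F,W)\ge\tau\}.
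\end{equation}
The word \emph{minimizer} refers to \eqref{eq:var} with $\tau=r^m$. The following result is our starting point.

\begin{theorem}[\cite{CV}; see also \cite{LZ}]\label{thm:cv}
The infimum in \eqref{eq:var} is attained, and $\log\pr(\cE_n)=-\frac12n^2\phi(r^m)+o(n^2)$. Conditioned on $\cE_n$, the cut distance from $G(n,p)$ to the set of minimizers tends to zero in probability.
\end{theorem}

Say that $W$ has $k$ \emph{blocks} if $[0,1]$ can be partitioned into $k$, and no fewer, measurable sets $C_1,\dots,C_k$ such that $W$ is almost everywhere equal to a constant $w_{ij}$ on each $C_i\times C_j$. Our main results are the next two theorems.

\begin{theorem}[Finitely many blocks]\label{thm:blocks}
For every $F$ and all $0<p<r<1$, every minimizer has finitely many blocks. The blocks can be ordered so that $w_{ij}$ is strictly increasing in each index, and $p\le w_{ij}<1$. For fixed $F$, the number of blocks is bounded on every compact subset of $\{(p,r):0<p<r<1\}$.
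\end{theorem}

\begin{theorem}[Error term]\label{thm:tail}
For every $F$ and all $0<p<r<1$, there is a constant $C$ such that for all $n\ge v$,
\[
-Cn\le \log\pr(\cE_n)+\frac{n^2}{2}\phi(r^m)\le Cn\log n .
\]
\end{theorem}

Thus the rate is a minimum over finitely many block sizes and edge probabilities, and the conditioned graph is close to a stochastic block model with a bounded number of communities. Theorem \ref{thm:tail} extends the tail estimate of \cite{CD} to all parameters and reduces the error in the exponent from $n^{3/2}$ to $n\log n$. Proposition \ref{pr:sharp} shows that no smaller error holds in general. Quantitative forms of Theorem \ref{thm:cv} also follow from the theory of nonlinear large deviations \cite{Augeri,CDembo,CookDembo,Eldan}, which is aimed at the case $p\to0$. To our knowledge, the errors obtained there for fixed $p$ are of order $n^{3/2}$ or larger.

Block structure has mostly been studied for the related problem of maximizing entropy with prescribed edge and subgraph densities. Kenyon, Radin, Ren and Sadun conjectured that the optimizers have finitely many blocks, and proved this for stars \cite{KRRS1}. They obtained two blocks near the Erd\H{o}s--R\'enyi curve in \cite{KRRS2}, and Radin and Sadun \cite{RS} treated edge and triangle densities near their extreme values. The preprint \cite{ARW} states a finiteness theorem for almost all values of the prescribed densities, under an independence condition. That statement does not give Theorem \ref{thm:blocks}, since the edge density of a minimizer of \eqref{eq:var} is not prescribed and could be exceptional. Our proofs use none of these results.

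Let us outline the proof of Theorem \ref{thm:blocks}. Each row $W(x,\cdot)$ of a minimizer must maximize the free energy $\Phi$ of one additional vertex, since otherwise a small set of vertices could be rewired with profit. This is a form of Zykov symmetrization, and a principle of the same kind appears in \cite{RS}. For an upper tail, $\Phi$ is the mean field functional of a ferromagnet. Hence its Hessian at a maximizer has at most one null direction, and that direction is a positive function. Since $\Phi$ is analytic, a maximizer that is not isolated lies on an arc of maximizers, and such an arc can never end. This contradicts compactness. The last step adapts an argument from the theory of analytic monotone dynamical systems \cite{Hirsch,JiangYu}.

For Theorem \ref{thm:tail}, we cut $\cE_n$ into $\ee^{O(n\log n)}$ cells. A cell fixes a weak regularity partition \cite{FK} and the number of neighbors of each vertex in each part. On a cell, correlations between the edges cost more entropy than they can save, up to an error $O(n)$. Conditioning followed by Pinsker's inequality is a familiar device in such problems; see, for example, \cite{KS}.

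\subsection{Example: Regular graphs}

Let $F$ be $d$-regular with $d\ge2$. The \emph{replica symmetric region} $\mathcal S$ is the set of $(p,r)$, $0<p<r<1$, for which $(r^d,I_p(r))$ lies on the convex minorant of $x\mapsto I_p(x^{1/d})$. Lubetzky and Zhao \cite{LZ} proved that the constant $r$ is the unique minimizer on $\mathcal S$, and that it is not a minimizer elsewhere.

\begin{theorem}\label{thm:reg}
There is an open set containing $\mathcal S$ on which every minimizer has at most two blocks.
\end{theorem}

Near boundary points of $\mathcal S$ with $r\ne(d-1)/d$, this is proved in \cite{LIKNY}, together with uniqueness and analytic expansions. At the exceptional point with $r=(d-1)/d$, that paper treats one curve of approach. Theorem \ref{thm:reg} covers a full neighborhood.

\subsection{Example: Triangles}

For $F=K_3$, the complement of $\mathcal S$ is, by \cite{LZ},
\[
\mathcal B=\{(p,r):0<p<p^*(r)\},\qquad p^*(r)=\bigl(1+(r^{-1}-1)^{1/(1-2r)}\bigr)^{-1}.
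\]
The function $p^*$ is continuous on $(0,1)$, satisfies $p^*(r)<r$, tends to zero at both ends, and has maximum $p^*(1/2)=p_c:=1/(1+\ee^2)$. The next theorem reaches the part of $\mathcal B$ that is far from the phase boundary.

\begin{theorem}\label{thm:tri}
Let $F=K_3$. There is $p_1>0$ such that for all $p\le p_1$ and all $r\in(p,1)$, every minimizer has at most two blocks.
\end{theorem}

\begin{cor}\label{cor:tri}
Let $F=K_3$. There is a compact set $\mathcal K\subset\mathcal B$ such that every minimizer has exactly two blocks on $\mathcal B\setminus\mathcal K$. Moreover, there is an absolute constant $k_0$ such that for all $0<p<r<1$, every minimizer has at most $k_0$ blocks.
\end{cor}

In particular, for $(p,r)\notin\mathcal K$, the rate $\phi(r^3)$ is exactly the minimum of
\[
\theta^2I_p(a)+2\theta(1-\theta)I_p(b)+(1-\theta)^2I_p(c)
\]
over $\theta,a,b,c\in[0,1]$ with
\[
\theta^3a^3+3\theta^2(1-\theta)ab^2+3\theta(1-\theta)^2b^2c+(1-\theta)^3c^3\ge r^3 .
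\]
A positive answer to the question of Lubetzky and Zhao for triangles would mean that $\mathcal K$ can be taken empty. We have not been able to prove this, and our arguments do not give values for $p_1$ or $k_0$.

The critical point shows that the logarithm in Theorem \ref{thm:tail} is needed.

\begin{prop}\label{pr:sharp}
For $F=K_3$, $p=p_c$ and $r=1/2$,
\[
\log\pr(\cE_n)+\frac{n^2}{2}\phi(r^3)\ge\Bigl(\frac14-o(1)\Bigr)n\log n .
\]
\end{prop}

\subsection{Example: Trees}

Without regularity, the two-block statement is false. In fact, the bound in Theorem \ref{thm:blocks} cannot be made independent of $F$.

\begin{theorem}\label{thm:tree}
For every $p\in(0,1)$ and every $k$, there are a tree $F$ and $r\in(p,1)$ such that every minimizer has at least $k$ blocks.
\end{theorem}

For comparison, consider the extremal problem of maximizing $t(F,W)$ at a given edge density. There, Blekherman and Patel \cite{BP} proved that monotone graphons suffice, and examples that need more than two blocks are given in \cite{BP,DS}.

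\section{Proofs}\label{sec:proof}

We write $\sigma(z)=1/(1+\ee^{-z})$, $\logit=\sigma^{-1}$ and $h=\logit p$, so that $I_p'(w)=\logit w-h$. The row $W(x,\cdot)$ is denoted by $W_x$. The set of measurable functions $[0,1]\to[0,1]$ is denoted by $\cF$ and is regarded as a subset of $L^2$.

\subsection{Proof of Theorem \ref{thm:blocks}}

We begin with some elementary facts.

\begin{lem}\label{lem:basic}
Every minimizer satisfies $W\ge p$ a.e., $t(F,W)=r^m$ and $\int W\le r$. The function $\phi_{F,p}$ is Lipschitz on $(-\infty,\tau]$ for each $\tau<1$, and $\phi_{F,p}(\tau)$ is jointly continuous in $p\in(0,1)$ and $\tau<1$.
\end{lem}

\begin{proof}
If the first assertion failed, $\max(W,p)$ would be better than $W$. If the second failed, so would be $(1-s)W+sp$ for small $s>0$. The third follows from $I_p(\int W)\le I_p(W)\le I_p(r)$. Next, for $s\in[0,1]$, replacing $W$ by $W+s(1-W)$ increases $t(F,W)$ by at least $sp^{m-1}(1-r)$ and, by convexity, increases $I_p(W)$ by at most $s\log(1/p)$. Since $\phi$ is nondecreasing and vanishes up to $p^m$, this gives the Lipschitz bound. Finally, $I_p(w)$ is continuous in $p$ uniformly in $w$.
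\end{proof}

For a graphon $W$ and $\beta\ge0$, define
\[
P(f)=\sum_{a\in V(F)}\int\prod_{b\sim a}f(x_b)\prod_{bc\in E(F-a)}W(x_b,x_c)\prod_{b\ne a}dx_b,
\qquad \Phi(f)=\beta P(f)-I_p(f).
\]
Let $\cM=\cM(W,p,\beta)$ be the set of maximizers of $\Phi$ on $\cF$.

\begin{lem}[Rows are optimal]\label{lem:rows}
If $W$ is a minimizer, there is $\beta$ with
\[
0<\beta\le \frac{\log(1/p)}{p^{m-1}(1-r)}
\]
such that $W_x\in\cM(W,p,\beta)$ for almost every $x$.
\end{lem}

\begin{proof}
Put $\Gamma(f)=(P(f),I_p(f))$, and let $\mathcal R\subset\mathbb R^2$ be the essential range of $x\mapsto\Gamma(W_x)$. We claim that the convex hull of $\Gamma(\cF)-\mathcal R$ misses the open quadrant $\{(y,z):y>0>z\}$.

Suppose that a convex combination $\sum_jc_j(\Gamma(f_j)-\rho_j)$, with $\rho_j\in\mathcal R$, lies in the quadrant. Fix a small $\eta>0$. For small $\eps$, choose disjoint sets $S_j$ of measure $c_j\eps$ on which $|\Gamma(W_x)-\rho_j|<\eta$, and let $S$ be their union. For $x\in S_j$ and $y\notin S$, replace $W(x,y)$ and $W(y,x)$ by $f_j(y)$. Tuples with two coordinates in $S$ have measure $O(\eps^2)$. So the pair $(t(F,W),I_p(W)/2)$ changes by
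\[
\sum_j\int_{S_j}\bigl(\Gamma(f_j)-\Gamma(W_x)\bigr)\,dx+O(\eps^2).
\]
This lies in the quadrant when $\eta$ and $\eps$ are small, which contradicts minimality.

By separation, there are $\alpha_0,\alpha_1\ge0$, not both zero, such that for almost every $x$ and all $f\in\cF$,
\[
\alpha_1\bigl(P(f)-P(W_x)\bigr)\le\alpha_0\bigl(I_p(f)-I_p(W_x)\bigr).
\]
If $\alpha_1=0$, then $W=p$, which is not feasible. Now take $f=1$, use $P(1)-P(W_x)\ge p^{m-1}\int(1-W_x)$, and integrate over $x$. This gives $\alpha_1p^{m-1}(1-r)\le\alpha_0\log(1/p)$. Hence $\alpha_0>0$, and $\beta=\alpha_1/\alpha_0$ works.
\end{proof}

The next lemma is the main step. It does not assume that $W$ is a minimizer.

\begin{lem}[Counting maximizers]\label{lem:count}
Let $0<p<1$ and $\beta\ge0$, and let $W\ge p$ be a graphon.
\begin{enumerate}
\item[(i)] The set $\cM$ is finite and nonempty. Each $f\in\cM$ satisfies
\begin{equation}\label{eq:mf}
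f=\sigma\bigl(h+\beta\nabla P(f)\bigr).
\end{equation}
If $f\ne g$ belong to $\cM$, then $f<g$ a.e.\ or $g<f$ a.e.
\item[(ii)] There are positive integers $\kappa(f)$, $f\in\cM$, with the following property. If $p_n\to p$, $0\le\beta_n\to\beta$, and graphons $W_n\ge p_n$ converge to $W$ in $L^2$, then
\[
\limsup_{n\to\infty}|\cM(W_n,p_n,\beta_n)|\le\sum_{f\in\cM}\frac{\kappa(f)+1}{2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We can write $P(f)=\sum_a\int k_a(y_1,\dots,y_{d_a})f(y_1)\cdots f(y_{d_a})\,dy$, where $d_a$ is the degree of $a$ and $k_a$ is a symmetric kernel with $p^m\le k_a\le1$. So $\nabla P$ is a continuous polynomial map from $L^2$ to $L^\infty$, and the Hessian $\nabla^2P(f)$ has a bounded kernel. Since some $d_a\ge2$, this kernel is at least $p^m$ whenever $f\ge p$. In the setting of (ii), we mark the objects belonging to $(W_n,p_n,\beta_n)$ with a subscript $n$. The kernels converge in $L^2$. Hence $\nabla P_n\to\nabla P$ in $L^2$ uniformly on bounded sets, and $\Phi_n\to\Phi$ uniformly on $\cF$.

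\emph{Step 1: Compactness.} On the weakly compact set $\cF$, the functional $P$ is weakly continuous and $I_p$ is weakly lower semicontinuous. So $\cM\neq\emptyset$. By convexity of $I_p$, any $f\in\cM$ also maximizes $g\mapsto\beta\langle\nabla P(f),g\rangle-I_p(g)$, and this gives \eqref{eq:mf}. In particular, $f\ge p$ and $f$ is bounded away from $1$.

Let $f_n\in\cM_n$, and pass to a subsequence converging weakly to some $f$. Then $\nabla P(f_n)\to\nabla P(f)$ pointwise and boundedly, so $\nabla P_n(f_n)\to\nabla P(f)$ in $L^2$. By \eqref{eq:mf}, $f_n\to f$ in $L^2$, and therefore $f\in\cM$. Thus $\cM$ is compact, and $\cM_n$ eventually lies in any given neighborhood of $\cM$.

\emph{Step 2: Order.} If $\beta=0$, then $\cM=\{p\}$. Let $\beta>0$ and $f,g\in\cM$. We have $I_p(f\vee g)+I_p(f\wedge g)=I_p(f)+I_p(g)$, so the lower bound on the Hessian gives
\[
0\ge\Phi(f\vee g)+\Phi(f\wedge g)-\Phi(f)-\Phi(g)\ge\beta p^m\int(f-g)_+\int(g-f)_+ .
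\]
So we may assume that $f\le g$. Then $\nabla P(g)-\nabla P(f)\ge p^m\int(g-f)$, and \eqref{eq:mf} shows that $f<g$ a.e.\ unless $f=g$.

\emph{Step 3: Reduction to one variable.} Fix $f\in\cM$, and consider the bounded operator
\[
A=\frac1{f(1-f)}-\beta\nabla^2P(f)
\]
on $L^2$. By maximality, $A\ge0$. If $u\ne0$ is real and $\int u=0$, then $u_+$ and $u_-$ are both nonzero. So for $\beta>0$,
\begin{equation}\label{eq:pos}
\langle u,Au\rangle=\langle|u|,A|u|\rangle+4\beta\langle u_+,\nabla^2P(f)u_-\rangle>0 .
\end{equation}
For $\beta=0$ the positivity is trivial. On a small ball around $(f,0)$ in the complex space $L^2\times\mathbb C$, define
\[
\Psi(g,\lambda)=\Bigl(g-\sigma\bigl(h+\lambda+\beta\nabla P(g)\bigr),\ \int g\Bigr).
\]
The argument of $\sigma$ is a holomorphic $L^\infty$-valued function with values in the strip $|\mathrm{Im}\,z|<1$, where $\sigma$ is holomorphic with bounded derivative. So $\Psi$ is holomorphic. Its derivative at $(f,0)$ is
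\[
(u,\mu)\mapsto\Bigl(f(1-f)(Au-\mu),\ \int u\Bigr),
\]
a compact perturbation of the identity. A real element of its kernel has $\int u=0$ and $\langle u,Au\rangle=0$, so it vanishes by \eqref{eq:pos}. Hence the derivative is invertible.

By the inverse function theorem, $(g_s,\lambda(s))=\Psi^{-1}(0,s)$ is defined and holomorphic for $s$ near $\int f$, and it is real for real $s$. The elements of $\cM$ near $f$ are of the form $g_s$ with $\lambda(s)=0$. For real $s$ we have $g_s\in\cF$ and $I_p'(g_s)=\lambda(s)+\beta\nabla P(g_s)$. The map $s\mapsto g_s$ is smooth into $L^\infty$ and $\int g_s=s$, so
\begin{equation}\label{eq:der}
\frac{d}{ds}\Phi(g_s)=-\lambda(s).
\end{equation}

\emph{Step 4: Finiteness.} Let $\cM'$ be the compact set of non-isolated points of $\cM$. If $f\in\cM'$, then the zeros of $\lambda$ accumulate at $\int f$, so $\lambda\equiv0$. Conversely, if $\lambda\equiv0$, then \eqref{eq:der} shows that $g_s\in\cM'$ for all real $s$ near $\int f$. Therefore $f\mapsto\int f$ has no maximum on $\cM'$, and $\cM'$ must be empty. This proves (i). It also shows that for each $f\in\cM$, the zero of $\lambda$ at $\int f$ has finite order. We call this order $\kappa(f)$.

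\emph{Step 5: Perturbation.} The maps $\Psi_n$ converge to $\Psi$ uniformly on a fixed complex ball around $(f,0)$. By Cauchy's estimates, their derivatives converge uniformly on a smaller ball. So for large $n$, the inverse function theorem applies to $\Psi_n$ on neighborhoods independent of $n$, and $\lambda_n\to\lambda$ uniformly on a disc around $\int f$. By Hurwitz's theorem, $\lambda_n$ has at most $\kappa(f)$ zeros in a smaller disc. Each element of $\cM_n$ near $f$ gives a real zero. By \eqref{eq:der} and Rolle's theorem, there is a further zero between any two of these. So there are at most $(\kappa(f)+1)/2$ such elements. With Step 1, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
Let $W$ be a minimizer. By Lemmas \ref{lem:rows} and \ref{lem:count}, almost every row is one of finitely many functions $f_1<\dots<f_k$ in $\cM$, each occurring on a set $C_i$ of positive measure. On $C_i\times C_j$ we have $W(x,y)=f_i(y)=f_j(x)$ a.e., so $W$ is constant there. The first two assertions follow.

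After a rearrangement, every minimizer is therefore nondecreasing in each variable. By Helly's selection theorem, any sequence of such graphons has a subsequence converging a.e., and hence in $L^2$. Suppose that the number of blocks tends to infinity along a sequence $(p_n,r_n)\to(p,r)$ with $0<p<r<1$. The multipliers $\beta_n$ of Lemma \ref{lem:rows} are bounded. So along a subsequence both $W_n$ and $\beta_n$ converge, which contradicts Lemma \ref{lem:count}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:tail}}

Put $\tau=r^m$. For a symmetric $n\times n$ matrix $M$ with entries in $[0,1]$ and zero diagonal, let $\xi_M$ be the law of the graph with independent edges of probabilities $M_{ij}$, and let
\[
t^*(M)=n^{-v}\sum_{x}\prod_{ab\in E(F)}M_{x_ax_b},\qquad \cI(M)=\sum_{i<j}I_p(M_{ij}).
\]
The first sum is over injective maps $x:V(F)\to[n]$. If $X$ denotes the adjacency matrix, then $\cE_n=\{t^*(X)\ge\tau_n\}$ with $\tau-O(1/n)\le\tau_n\le\tau$. Viewing $M$ as a step graphon gives
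\begin{equation}\label{eq:disc}
\cI(M)\ge\tfrac12n^2\phi(t^*(M))-O(n).
\end{equation}

\begin{lem}\label{lem:tilt}
For each $\eta>0$ there is $C=C(F,p,\eta)$ with the following property. If the off-diagonal entries of $M$ lie in $[\eta,1-\eta]$, $t^*(M)\ge\tau+C/n$ and $\xi_M(\mathcal A)\ge3/4$, then
\[
\pr(\cE_n\cap\mathcal A)\ge\tfrac14\exp(-\cI(M)-Cn).
\]
\end{lem}

\begin{proof}
Changing one edge changes $t^*(X)$ by $O(n^{-2})$. So under $\xi_M$, the variable $t^*(X)$ has mean $t^*(M)$ and variance $O(n^{-2})$. Also, $\log(d\xi_M/d\pr)$ has mean $\cI(M)$ and variance $O(n^2)$. By Chebyshev's inequality, for large $C$ the part of $\cE_n\cap\mathcal A$ on which $\log(d\xi_M/d\pr)\le\cI(M)+Cn$ has $\xi_M$-probability at least $1/4$.
\end{proof}

For the lower bound in Theorem \ref{thm:tail}, take a minimizer with blocks $C_i$ and values $w_{ij}\in[p,1)$. Divide $[n]$ into classes of sizes $n|C_i|+O(1)$, and let $M$ have off-diagonal entries $w_{ij}+C'/n$. If $C'$ is a large constant and $n$ is large, Lemma \ref{lem:tilt} applies, and $\cI(M)=\frac12n^2\phi(\tau)+O(n)$.

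The upper bound rests on the following estimate. Here $D(\cdot\,\|\,\cdot)$ denotes relative entropy.

\begin{lem}[Mean field bound on a cell]\label{lem:cell}
Let $V_1,\dots,V_K$ be a partition of $[n]$, and let $\Pi$ be the orthogonal projection onto the vectors that are constant on each part. Let $\Q$ be a law on adjacency matrices under which $X\Pi$ is deterministic and $\|X-\Pi X\Pi\|_{\op}\le\eps n$ almost surely. Put $M=\E_\Q X$ and $D=D(\Q\,\|\,\xi_M)$. Then
\[
n^2\bigl|\E_\Q t^*(X)-t^*(M)\bigr|\le v^vm^2\bigl(m\eps D+2\sqrt{KnD}\bigr).
\]
\end{lem}

\begin{proof}
Write $Y=X-M$ and $\bar X=\Pi X\Pi$. Then $\bar X$ is deterministic with entries in $[0,1]$, $Y\Pi=0$, and $\|M-\bar X\|_{\op}\le\eps n$. Below, $\E$ means $\E_\Q$ and $\|\cdot\|$ is the Euclidean norm.

Let $\chi:[n]\to V(F)$ be a uniformly random coloring, independent of $X$, and put
\[
T_\chi(X)=n^{2-v}\sum_{x:\ \chi(x_a)=a\ \forall a}\ \prod_{ab\in E(F)}X_{x_ax_b}.
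\]
The average of $T_\chi$ over $\chi$ is $v^{-v}n^2t^*$. For an edge $e=ab$, let $X^e$ be the vector of entries $X_{xy}$ with $\chi(x)=a$ and $\chi(y)=b$, and define $Y^e$ likewise. Different edges of $F$ use disjoint sets of pairs.

Order the edges of $F$, and order the pairs in $[n]$ so that those of $X^{e'}$ precede those of $X^e$ whenever $e'<e$. For a pair $j$, let $\Delta_j$ be the conditional expectation of $Y_j$ given the earlier entries. The chain rule and Pinsker's inequality give
\begin{equation}\label{eq:pinsker}
\E\|\Delta\|^2\le D/2 .
\end{equation}
Expand $T_\chi(M+Y)$, and group the terms according to the last two edges that carry a factor $Y$. The terms linear in $Y$ have mean zero, so
\begin{equation}\label{eq:expand}
\E T_\chi(X)-T_\chi(M)=\sum_{e'<e}\E\langle Y^e,B^{e,e'}Y^{e'}\rangle=\sum_{e'<e}\E\langle\Delta^e,B^{e,e'}Y^{e'}\rangle .
\end{equation}
Here $B^{e,e'}$ is the matrix of the bilinear form obtained from $T_\chi$ by placing its two arguments on $e$ and $e'$, placing $X$ on the edges before $e'$, and placing $M$ on all remaining edges.

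Fix $e'<e$ and write $B=B^{e,e'}$. Call an edge other than $e$ and $e'$ \emph{free} if it contains no common vertex of $e$ and $e'$. Let $B_0$ be defined like $B$, but with $\bar X$ on all free edges, and put $B_1=B-B_0$. Both matrices are determined by the entries preceding $X^{e'}$.

\emph{The matrix $B_1$.} We claim that $\|B_1\|_{\op}\le m\eps$. Replace the factors on the free edges one at a time. For test vectors $Z$ and $Z'$, a replacement on the edge $st$ produces a term
\[
n^2\,\mathrm{Av}_{x\in[n]^v}\bigl[R(x_s,x_t)\,Z\,Z'\cdot(\text{factors in }[0,1])\bigr],\qquad\|R\|_{\op}\le\eps n,
\]
where the color constraints are among the factors. Fix all variables except $x_s$ and $x_t$. Every factor other than $R$ now depends on at most one of them. Since $st$ is free, $Z$ and $Z'$ do not depend on the same one. So the average over $x_s,x_t$ is at most $\eps\zeta\zeta'$ in absolute value, where $\zeta$ and $\zeta'$ are the root mean squares of $Z$ and $Z'$ over $x_s,x_t$. By the Cauchy--Schwarz inequality in the other variables, the whole term is at most $\eps\|Z\|\|Z'\|$. This proves the claim.

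If $e$ and $e'$ meet, then $B_1$ has at most $n^3$ nonzero entries, each of size at most $1/n$. Otherwise it has at most $n^4$ entries, each of size at most $n^{-2}$. In both cases its squared Hilbert--Schmidt norm is at most $n$. The entries of $Y^{e'}-\Delta^{e'}$ are martingale differences bounded by $1$, so $\E\|B_1(Y^{e'}-\Delta^{e'})\|^2\le n$. With \eqref{eq:pinsker}, we get
\begin{equation}\label{eq:B1}
\bigl(\E\|B_1Y^{e'}\|^2\bigr)^{1/2}\le\sqrt n+m\eps\sqrt D .
\end{equation}

\emph{The matrix $B_0$.} Write $e'=cc'$ with $c'\notin e$. Every other edge at $c'$ is free, so its factor in $B_0$ depends on $x_{c'}$ only through the part containing $x_{c'}$. Put
\[
S(x,i)=\sum_{y\in V_i}Y_{xy}\ind\{\chi(y)=c'\}.
\]
Summing over $x_{c'}$ first, we see that each entry of $B_0Y^{e'}$ is bounded in absolute value by $n^{-1}\sum_i|S(x_c,i)|$ if $c\in e$, and by $n^{-2}\sum_{x,i}|S(x,i)|$ if $c\notin e$. In both cases,
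\[
\|B_0Y^{e'}\|^2\le\frac Kn\sum_{x,i}S(x,i)^2 .
\]
Since $Y\Pi=0$, the variable $S(x,i)$ has mean zero with respect to $\chi$, and its variance is at most $|V_i|$. So the average of $\|B_0Y^{e'}\|^2$ over $\chi$ is at most $Kn$.

Now average \eqref{eq:expand} over $\chi$. The lemma follows from the Cauchy--Schwarz inequality, \eqref{eq:pinsker}, \eqref{eq:B1} and the last bound.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:tail}]
Let $\Lambda$ be a Lipschitz constant of $\phi$ on $(-\infty,\tau]$, and take $\eps=1/(\Lambda v^vm^3)$. We use the weak regularity lemma \cite{FK} in the following form: there is $K=K(\eps)$ such that every graph has a partition into at most $K$ parts with $\|X-\Pi X\Pi\|_{\op}\le\eps n$. This follows from the usual cut norm form, because a symmetric matrix $R$ with entries in $[-1,1]$ satisfies $\|R\|_{\op}^4\le\mathrm{tr}\,R^4\le4n^4\|R\|_\square$, where $\|\cdot\|_\square$ is the normalized cut norm \cite[Chapter 8]{Lovasz}.

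Choose such a partition for each graph in $\cE_n$. Put two graphs in the same cell if they have the same partition and the same matrix $X\Pi$. The latter only records the number of neighbors of each vertex in each part, so there are at most $K^nn^{Kn}$ cells.

Let $\Q$ be $\pr$ conditioned on a cell $\mathcal C$, and let $M$ and $D$ be as in Lemma \ref{lem:cell}. Then
\[
-\log\pr(\mathcal C)=D(\Q\,\|\,\pr)=\cI(M)+D,\qquad\E_\Q t^*(X)\ge\tau-O(1/n).
\]
By \eqref{eq:disc} and Lemma \ref{lem:cell},
\[
-\log\pr(\mathcal C)\ge\frac{n^2}{2}\phi(\tau)+\frac D2-\Lambda v^vm^2\sqrt{KnD}-O(n)\ge\frac{n^2}{2}\phi(\tau)-O(n),
\]
uniformly over the cells. Summing over the cells completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}

Suppose that $(p_n,r_n)\to(p,r)\in\mathcal S$ and that there are minimizers $W_n$ with at least three blocks. As in the proof of Theorem \ref{thm:blocks}, we may assume that $W_n\to W$ in $L^2$ and $\beta_n\to\beta$. By Lemma \ref{lem:basic}, $W$ is a minimizer at $(p,r)$. So $W\equiv r$ by \cite{LZ}.

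Now $P(f)=vr^{m-d}(\int f)^d$. Hence the elements of $\cM$ are constants, and in the proof of Lemma \ref{lem:count} we have $g_s\equiv s$ and
\[
\lambda(s)=I_p'(s)-\beta vdr^{m-d}s^{d-1}.
\]
Direct computation gives
\[
s^d\bigl(s^{1-d}\lambda(s)\bigr)'=\frac1{1-s}-(d-1)I_p'(s),\qquad
\Bigl(\frac1{1-s}-(d-1)I_p'(s)\Bigr)'=\frac{sd-(d-1)}{s(1-s)^2}.
\]
The last function has one zero in $(0,1)$, and it is simple. By Rolle's theorem, $\lambda$ has at most three zeros in $(0,1)$, counted with multiplicity. Between two elements of $\cM$ there is a further zero, so $\sum_{f\in\cM}\kappa(f)+|\cM|-1\le3$. Lemma \ref{lem:count}(ii) now shows that $W_n$ has at most two blocks for large $n$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:tri}}

Suppose that along a sequence $p\to0$, with $r=r(p)$, there are minimizers $W$ with at least three blocks. We pass to subsequences freely, and all error terms are uniform over the rows of $W$. Steps 2 and 3 follow the ideas behind the clique and hub dichotomy of Lubetzky and Zhao \cite{LZsparse}, which describes the value of $\phi$ asymptotically. Steps 1, 4 and 5 turn this approximate description into an exact one.

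Put $L=-h\to\infty$ and $\gamma=3\beta$. We take $W$ to be exactly a step function, so that every row maximizes
\[
\Phi(f)=\gamma\langle f,Wf\rangle-I_p(f).
\]
In particular, $\Phi(f)\ge\Phi(p)\ge0$ for every row $f$. Equation \eqref{eq:mf} reads
\begin{equation}\label{eq:logit}
\logit W(x,y)=-L+2\gamma\langle W_x,W_y\rangle .
\end{equation}

\emph{Step 1: A contraction.} Let $f<g$ be two rows. Suppose that at each point, $\logit f$ and $\logit g$ are both at least $\ell$ or both at most $-\ell$, where $\ell>0$. Since $\sigma'(z)\le\ee^{-|z|}$, we get $0<g-f\le2\gamma\ee^{-\ell}W(g-f)$. Hence
\begin{equation}\label{eq:contr}
2\gamma\|W\|_2\,\ee^{-\ell}\ge1 .
\end{equation}
So the following statement gives a contradiction, because two of the three rows must fall in the same class.
\begin{itemize}
\item[($*$)] We have $\gamma\|W\|_2=O(L)$. Moreover, the rows fall into two classes such that $|\logit W(x,y)|\ge L/2$, with a sign that depends only on the classes of $W_x$ and $W_y$.
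\end{itemize}

\emph{Step 2: Entropy estimates.} Uniformly in $w\in[0,1]$,
\begin{equation}\label{eq:lin}
I_p(w)=Lw+O(1).
\end{equation}
Since $I_p''(w)\ge1/w$, we also have $I_p(p+u)\ge q(u):=(p+u)\log(1+u/p)-u$. The function $q(u)/u$ is increasing, $q(u)/u^2$ is decreasing, and $q(\eta)\sim\eta L$ for fixed $\eta>0$. So if $\eta=\eta(p)\to0$ slowly enough, then
\begin{equation}\label{eq:quad}
I_p(p+u)\ge(1-o(1))\frac{Lu^2}{\max(u,\eta)}\qquad(0\le u\le1-p).
\end{equation}

Let $J=I_p(W)/L$. Compare $W$ with the graphon equal to $1$ on a square $A\times A$ and to $p$ elsewhere, whose triangle density is at least $p^3+(1-p^3)|A|^3$. Compare it also with the graphon equal to $1$ on the rows and columns of a set $A$ and to $p$ elsewhere, whose triangle density is at least $p^3+3|A|(1-|A|)^2(p-p^3)$. These give
\begin{equation}\label{eq:J}
J\le(1+o(1))(r^3-p^3)^{2/3},\qquad\text{and}\qquad
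J\le\Bigl(\frac23+o(1)\Bigr)\frac{r^3-p^3}{p}\quad\text{if }r=O(p).
\end{equation}
Put $V=(W-p)\ind\{W-p>\eta\}$ and $\omega(x)=\int V(x,y)\,dy$. By \eqref{eq:quad} and \eqref{eq:J},
\[
\|V\|_1\le(1+o(1))J=O(r^2),\qquad\|W-p-V\|_2=o(r),\qquad\|W\|_2=O(r).
\]
The triangle density is a trilinear form bounded by the product of the $L^2$ norms. Expanding $t(K_3,p+V)$, we therefore obtain
\begin{equation}\label{eq:T}
r^3=p^3+3p\int\omega^2+t(K_3,V)+o(r^3).
\end{equation}

\emph{Step 3: Approximate structure.} We show that one of the following holds along a subsequence.
\begin{itemize}
\item[(C)] There is a set $A$ of measure $\alpha$ such that $p\le(\frac23+o(1))\alpha$ and $\|W-p-\ind_{A\times A}\|_2=o(\alpha)$.
\item[(H)] We have $r=O(p)$ and $\|W-p-V_B\|_2=o(p)$. Here $0\le V_B\le1$, and $V_B$ vanishes outside the rows and columns of a set $B$ of measure $O(p^{3/2})$.
\end{itemize}

First we record a stability property. Suppose that a graphon $U$ satisfies $\|U\|_1\le(1+o(1))\alpha^2$ and $t(K_3,U)\ge(1-o(1))\alpha^3$. We claim that $\|U-\ind_{A\times A}\|_2=o(\alpha)$ for some $A$ with $|A|\sim\alpha$. Let $\rho$ be the top eigenvalue of $U$, and let $g\ge0$ be an eigenfunction with $\|g\|_2^2=\rho$. The inequalities
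\[
t(K_3,U)\le\rho\|U\|_2^2\le\|U\|_2^3\le\|U\|_1^{3/2}
\]
are all asymptotic equalities. So $\rho\sim\alpha$, $\|U-g\otimes g\|_2=o(\alpha)$ and $\int U(1-U)=o(\alpha^2)$. It follows that $\int\dist(g\otimes g,\{0,1\})^2=o(\rho^2)$. If $z,z'$ are independent points with density $g^2/\rho$, this says that $g(z)g(z')\to1$ in probability. By independence, $g(z)\to1$ in probability. For $A=\{|g-1|\le\eps\}$ with $\eps\to0$ slowly, we get $\|g-\ind_A\|_2^2=o(\alpha)$. The claim follows.

If $r/p\to\infty$, then \eqref{eq:T} gives $t(K_3,V)\sim r^3$, and the claim yields (C) with $\alpha\sim r$.

Otherwise we may assume that $r^3/p^3\to1+\delta$ with $0\le\delta<\infty$. Put $B=\{\omega>\sqrt p\}$, so that $|B|=O(p^{3/2})$. Let $U=V\ind_{B^c\times B^c}$ and $V_B=V-U$. We may assume that $p^{-2}\int_B\omega\to\theta$ and $p^{-2}\|U\|_1\to a^2$ with $a\ge0$. Then $p^{-2}\|V\|_1\to c:=2\theta+a^2$. Also,
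\[
\int\omega^2\le\int_B\omega+\sqrt p\,\|V\|_1,\qquad t(K_3,V)\le t(K_3,U)+3|B|\|V\|_1 .
\]
Hence \eqref{eq:J} and \eqref{eq:T} give
\[
\max\bigl(c^{3/2},\tfrac32c\bigr)\le\delta\le3\theta+a^3=\tfrac32(c-a^2)+a^3 .
\]
The right side is a strictly convex function of $a^2\in[0,c]$, with endpoint values $\frac32c$ and $c^{3/2}$. So either $a=0$, which gives (H), or else $\theta=0$, $\delta=a^3$ and $a\ge3/2$. In the second case, $\|V_B\|_2=o(p)$ and $t(K_3,U)\sim(ap)^3$. The claim then yields (C) with $\alpha\sim ap$.

\emph{Step 4: The rows in case} (C). Here $\|W\|_2=O(\alpha)$. Put $b=\gamma\alpha/L$. For $f\in\cF$, write $\bar f=\int f$ and $f_A=\alpha^{-1}\int_Af$. Then
\begin{equation}\label{eq:formC}
\frac\gamma L\langle f,Wf\rangle=b\Bigl[\alpha f_A^2+\frac p\alpha\bar f^{\,2}+o(1)\|f\|_2^2\Bigr].
\end{equation}

We first show that $b\le1+o(1)$. Suppose instead that $b\ge1+\eps$ for a fixed $\eps>0$. Since $I_p(\ind_A)=\alpha L+O(p)$, the value $\Phi(\ind_A)$ is at least a positive constant times $Lb\alpha$. By \eqref{eq:formC}, every row then satisfies $\|f\|_2^2\ge\eps'\alpha$ for a fixed $\eps'>0$. But $\int_{A^c}\|W_x\|_2^2\,dx=o(\alpha)$ by (C), so $\alpha\to1$. Now \eqref{eq:lin} and \eqref{eq:formC} give $\Phi(f)/(Lb)=\bar f^{\,2}-\bar f/b+o(1)$. Comparison with $f=1$ shows that every row has $\bar f\to1$. By \eqref{eq:logit}, $\logit W\ge\gamma/2$ everywhere, and $\gamma\ge L\to\infty$. This contradicts \eqref{eq:contr}.

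So $b\le1+o(1)$, and in particular $\gamma\|W\|_2=O(L)$. Let $f$ be a row, and put $s=\int_{A^c}f^2$. We have $2p\sqrt s\le\sqrt p\,s+p^{3/2}=o(s)+o(\alpha)$. Using \eqref{eq:lin} on $A$ and \eqref{eq:quad} on $A^c$, we get
\[
\frac{I_p(f)}L\ge\alpha f_A+(1-o(1))s-o(\alpha).
\]
Also,
\[
\frac p\alpha\bar f^{\,2}\le\frac p\alpha(\alpha+\sqrt s)^2\le\Bigl(\frac23+o(1)\Bigr)s+o(\alpha),\qquad\|f\|_2^2\le\alpha+s .
\]
Thus $\Phi(f)\ge0$ implies that
\[
\alpha f_A(1-f_A)+\alpha(1-b)f_A^2+\Bigl(\frac13-o(1)\Bigr)s\le o(\alpha).
\]
Hence every row is within $o(\sqrt\alpha)$ in $L^2$ of either $0$ or $\ind_A$. By (C), the second kind occurs, so $b\to1$. By \eqref{eq:logit}, $\logit W(x,y)=(1+o(1))L$ if both rows are of the second kind, and $\logit W(x,y)=-(1+o(1))L$ otherwise. This proves ($*$).

\emph{Step 5: The rows in case} (H). Here $\|W\|_2=O(p)$. Put $b=\gamma p/L$. Since $\langle f,V_Bf\rangle\le2|B|\bar f$, we have
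\begin{equation}\label{eq:formH}
\frac\gamma L\langle f,Wf\rangle=b\bigl[\bar f^{\,2}+O(\sqrt p)\bar f+o(1)\|f\|_2^2\bigr].
\end{equation}
Averaging over the rows shows that $\max\Phi\le\gamma r^3=O(bLp^2)$. On the other hand, $\Phi(1)\ge bL-\log(1/p)$. So $b\le1+o(1)$ and $\gamma\|W\|_2=O(L)$.

For a row $f$, the inequality $\Phi(f)\ge0$, together with \eqref{eq:lin} and \eqref{eq:formH}, gives
\[
\bar f(1-\bar f)+(1-b)\bar f^{\,2}\le o(1).
\]
So each row is either \emph{low}, with $\bar f=o(1)$, or \emph{high}, with $\bar f=1-o(1)$. If there is a high row, then $b\to1$.

Let $f$ be low, and put $j=I_p(f)/L$. By \eqref{eq:quad}, $\|f\|_2^2=O(j+p^2)$. By Jensen's inequality and \eqref{eq:quad}, $\bar f\le p+o(\sqrt j)$. Inserting these bounds in \eqref{eq:formH} and using $\Phi(f)\ge0$, we obtain $j\le o(j)+o(p)$. Therefore $\|f\|_2^2=o(p)$.

By \eqref{eq:logit}, $\logit W(x,y)=-(1+o(1))L$ if both rows are low. If one of them is high, then $W\ge p$ gives $\langle W_x,W_y\rangle\ge(1-o(1))p$, so $\logit W(x,y)\ge(1-o(1))L$. This proves ($*$) and completes the proof of the theorem. \qed

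\begin{proof}[Proof of Corollary \ref{cor:tri}]
The set $\{(p,r):p_1\le p\le p^*(r)\}$ is a compact subset of $\{0<p<r<1\}$. Remove from it the open set of Theorem \ref{thm:reg}, and call the remainder $\mathcal K$. This is a compact subset of $\mathcal B$. Outside $\mathcal K$ there are at most two blocks, by Theorems \ref{thm:reg} and \ref{thm:tri}. On $\mathcal B$ there are at least two, by \cite{LZ}. On $\mathcal K$ the number of blocks is bounded, by Theorem \ref{thm:blocks}.
\end{proof}

\subsection{Proof of Proposition \ref{pr:sharp}}

Since $(p_c,1/2)\in\mathcal S$, we have $\phi(1/8)=I_p(1/2)$. At $p=p_c$,
\begin{equation}\label{eq:taylor}
I_p(\tfrac12+u)=I_p(\tfrac12)+2u+2u^2+O(u^4).
\end{equation}
Let $\ell=\lfloor n^{1/4}/(3\log n)\rfloor$. Consider the $\ell^{n-1}$ vectors $a=(a_1,\dots,a_n)$ with entries in $\{n^{-1/4}j/\ell:1\le j\le\ell\}$ and $a_1=n^{-1/4}$. For each of them, put
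\[
z_i=a_i-\frac1n\sum_ja_j,\qquad s^2=\frac1n\sum_iz_i^2\le n^{-1/2},\qquad\rho=\frac12-2s^2+\frac{C'}n,
\]
and let $M_{ij}=\rho+z_i+z_j$ for $i\ne j$.

If the diagonal is filled in by the same formula, the resulting matrix has triangle density $\rho^3+3\rho s^2$. Hence $t^*(M)=\frac18+\frac{3C'}{4n}+O(1/n)$, where for large $n$ the implied constant does not depend on $C'$. We fix $C'$ so large that Lemma \ref{lem:tilt} applies. The averages of $u=M_{ij}-\frac12$ and of $u^2$ are $-2s^2+O(1/n)$ and $2s^2+O(1/n)$, and $u^4=O(1/n)$. So \eqref{eq:taylor} gives $\cI(M)=\frac12n^2I_p(\frac12)+O(n)$.

Let $\mathcal A_a$ be the event that $|\deg(i)-\deg(1)-n(a_i-a_1)|\le\sqrt n\log n$ for all $i$. By Hoeffding's inequality, $\xi_M(\mathcal A_a)\to1$ uniformly in $a$. These events are disjoint, because $n^{3/4}/\ell>2\sqrt n\log n$. Summing the bound of Lemma \ref{lem:tilt} over $a$, we get
\[
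\log\pr(\cE_n)\ge-\tfrac12n^2I_p(\tfrac12)+(n-1)\log\ell-O(n),
\]
as required. \qed

\subsection{Proof of Theorem \ref{thm:tree}}

We use induction on $k$. For $k=1$, take the path with two edges and any $r$. Suppose that the statement holds for $k$, with a tree $F$ and the level $\tau=r^m$. Choose a root in $F$. Form the tree $F_N$ from $N$ disjoint copies of $F$ and one new vertex joined to all the roots. We consider \eqref{eq:var} for $F_N$ at the level $\tau^N$, which corresponds to the parameter $r^{m/(m+1)}\in(p,1)$. If $t_y(W)$ is the density of $F$ with its root fixed at $y$, then
\begin{equation}\label{eq:apex}
t(F_N,W)=\int\Bigl(\int W(x,y)\,t_y(W)\,dy\Bigr)^Ndx .
\end{equation}

Let $\tau'\in(\tau,1)$ and $\theta\in(0,1)$. Take a graphon attaining $\phi_{F,p}(\tau')$, and set it equal to $1$ on the rows and columns of a set of measure $\theta$. By \eqref{eq:apex}, its $F_N$-density is at least $\theta(\tau')^N$, which exceeds $\tau^N$ for large $N$. Its cost is at most $\phi_{F,p}(\tau')+2\theta\log(1/p)$. By Lemma \ref{lem:basic}, it follows that
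\begin{equation}\label{eq:limsup}
\limsup_{N\to\infty}\phi_{F_N,p}(\tau^N)\le\phi_{F,p}(\tau).
\end{equation}

Suppose that for infinitely many $N$ there is a minimizer $W_N$ for $F_N$ with at most $k$ blocks. Order the blocks as in Theorem \ref{thm:blocks}, and pass to a subsequence along which their number is constant and their sizes and values converge. Let $W$ be the limiting step graphon, and let $f_N$ be the largest row of $W_N$. Since $t_y(W_N)\ge p^m$, equation \eqref{eq:apex} gives
\[
\tau\le\int f_N(y)\,t_y(W_N)\,dy\le t(F,W_N)-p^m\int(1-f_N).
\]
Together with \eqref{eq:limsup}, this shows that $W$ is a minimizer for $F$. So $t(F,W)=\tau$, and hence $\int(1-f_N)\to0$. By Theorem \ref{thm:blocks}, $W$ is bounded away from $1$ almost everywhere. Therefore the measure of the top block of $W_N$ tends to zero, and $W$ has at most $k-1$ blocks. This contradicts the induction hypothesis. So for large $N$, every minimizer for $F_N$ has at least $k+1$ blocks. \qed

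\begin{thebibliography}{99}

\bibitem{ARW} Alvarado, J., Ramon, J. and Wang, Y. (2026). Constrained multi-relational graphons with maximum entropy. Preprint, arXiv:2607.22383.

\bibitem{Augeri} Augeri, F. (2020). Nonlinear large deviation bounds with applications to Wigner matrices and sparse Erd\H{o}s--R\'enyi graphs. \emph{Ann. Probab.} \textbf{48} 2404--2448.

\bibitem{BP} Blekherman, G. and Patel, S. (2024). Threshold graphs maximise homomorphism densities. \emph{Combin. Probab. Comput.} \textbf{33} 300--318.

\bibitem{CDembo} Chatterjee, S. and Dembo, A. (2016). Nonlinear large deviations. \emph{Adv. Math.} \textbf{299} 396--450.

\bibitem{CD} Chatterjee, S. and Dey, P. S. (2010). Applications of Stein's method for concentration inequalities. \emph{Ann. Probab.} \textbf{38} 2443--2485.

\bibitem{CV} Chatterjee, S. and Varadhan, S. R. S. (2011). The large deviation principle for the Erd\H{o}s--R\'enyi random graph. \emph{European J. Combin.} \textbf{32} 1000--1017.

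\bibitem{CookDembo} Cook, N. and Dembo, A. (2020). Large deviations of subgraph counts for sparse Erd\H{o}s--R\'enyi graphs. \emph{Adv. Math.} \textbf{373} 107289.

\bibitem{DS} Day, A. N. and Sarkar, A. (2021). On a conjecture of Nagy on extremal densities. \emph{SIAM J. Discrete Math.} \textbf{35} 294--306.

\bibitem{Eldan} Eldan, R. (2018). Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} \textbf{28} 1548--1596.

\bibitem{FK} Frieze, A. and Kannan, R. (1999). Quick approximation to matrices and applications. \emph{Combinatorica} \textbf{19} 175--220.

\bibitem{Hirsch} Hirsch, M. W. Chain transitive sets for smooth strongly monotone dynamical systems. Available at arXiv:1204.1703.

\bibitem{JiangYu} Jiang, J.-F. and Yu, S.-X. (1996). Stable cycles for attractors of strongly monotone discrete-time dynamical systems. \emph{J. Math. Anal. Appl.} \textbf{202} 349--362.

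\bibitem{KRRS1} Kenyon, R., Radin, C., Ren, K. and Sadun, L. (2017). Multipodal structure and phase transitions in large constrained graphs. \emph{J. Stat. Phys.} \textbf{168} 233--258.

\bibitem{KRRS2} Kenyon, R., Radin, C., Ren, K. and Sadun, L. (2018). Bipodal structure in oversaturated random graphs. \emph{Int. Math. Res. Not. IMRN} \textbf{2018} 1009--1044.

\bibitem{KS} Kozma, G. and Samotij, W. (2023). Lower tails via relative entropy. \emph{Ann. Probab.} \textbf{51} 665--698.

\bibitem{LIKNY} Lim, S., Im, S., Kim, T., Nam, K. and Yang, H. (2026). Bipodal optimizers in the upper-tail variational problem for regular subgraph densities. Preprint, arXiv:2609.15222.

\bibitem{Lovasz} Lov\'asz, L. (2012). \emph{Large Networks and Graph Limits}. Amer. Math. Soc., Providence, RI.

\bibitem{LZ} Lubetzky, E. and Zhao, Y. (2015). On replica symmetry of large deviations in random graphs. \emph{Random Structures Algorithms} \textbf{47} 109--146.

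\bibitem{LZsparse} Lubetzky, E. and Zhao, Y. (2017). On the variational problem for upper tails in sparse random graphs. \emph{Random Structures Algorithms} \textbf{50} 420--436.

\bibitem{RS} Radin, C. and Sadun, L. Emergence in graphs with near-extreme constraints. Preprint.

\end{thebibliography}

\end{document}
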